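\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\e}{\epsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
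\renewcommand{\Im}{\operatorname{Im}}

\title{Dynamical classification and spectral dichotomy for analytic one-frequency Schr\"odinger operators on the strip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for every irrational frequency, a typical analytic potential with values in the Hermitian matrices of any size has no critical energy. For Diophantine frequencies, we show that the spectrum is purely absolutely continuous near every subcritical energy. As a consequence, Avila's spectral dichotomy holds for Hermitian potentials on strips of arbitrary width.
\end{abstract}

\section{Introduction}

A classification of dynamical systems is most useful when the cases it leaves undescribed are rare. A model is Lyubich's theorem that almost every real quadratic map is regular or stochastic \cite{Ly}. For quasi-periodic cocycles the corresponding result is Avila's global theory.

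Let $\T=\R/\Z$ and $\alpha\in\R\setminus\Q$. An analytic map $A:\T\to\GL(r,\C)$ defines the \emph{one-frequency cocycle} $(x,v)\mapsto(x+\alpha,A(x)v)$. Its iterates are $A_n(x)=A(x+(n-1)\alpha)\cdots A(x)$, with $A_0=I$ and $A_{-n}(x)=A_n(x-n\alpha)^{-1}$. We denote the Lyapunov exponents of $A(\cdot+iy)$ by $L_1(y)\ge\dots\ge L_r(y)$, and put $L^j=L_1+\dots+L_j$, $L^0=0$. The right slopes of these functions at $0$, divided by $2\pi$, are the \emph{accelerations}.

Using the acceleration, Avila \cite{A15} divided the spectrum of a scalar Schr\"odinger operator into subcritical, critical and supercritical energies, and proved that a typical potential has no critical energy. With almost reducibility \cite{A10,A23} and localization \cite{BG}, this gives his \emph{spectral dichotomy}: a typical operator is the direct sum of an absolutely continuous operator and a localized one, with disjoint spectra.

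Hou, Pan and Zhou \cite{HPZ} asked whether the classification by accelerations extends to cocycles of higher dimension, and carried it out for $\SO(3,\R)$. In this paper we treat Schr\"odinger cocycles of arbitrary dimension, where zero and non-zero exponents may coexist, and we extend both the classification and the dichotomy.

\subsection{Accelerations and critical energies}

Fix $m\ge1$ and $h>0$. Let $\cV$ be the real Banach space of $1$-periodic $m\times m$ matrix functions that are continuous on $|\Im z|\le h$, holomorphic inside, and Hermitian on $\R$. For $V\in\cV$ consider, on $\ell^2(\Z,\C^m)$,
\[
(H_{V,x}u)_n=u_{n+1}+u_{n-1}+V(x+n\alpha)u_n .
\]
The equation $H_{V,x}u=Eu$ corresponds to the cocycle $A^{V-E}$, where
\[
A^V=\begin{pmatrix}-V&-I\\ I&0\end{pmatrix}.
\]
We write $L_j(V,y)$ and $L^j(V,y)$ for the exponents of $A^V$. At $y=0$ they come in opposite pairs. Let $k=k(V)\le m$ be the number of positive ones. We call $V$
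\begin{enumerate}
\item \emph{hyperbolic} if $k=m$;
\item \emph{subcritical} if $k<m$ and $L^j(V,\cdot)$ is affine near $0$ for all $k\le j\le 2m-k$;
\item \emph{critical} otherwise.
\end{enumerate}
A real energy $E$ has the type of $V-E$. Hyperbolic energies in the spectrum are \emph{supercritical}. We call $V$ \emph{acritical} if it has no critical energy. For $m=1$ these are Avila's notions.

Let $(e_j)$ be a basis of the real space of Hermitian trigonometric polynomials, with $\sum\|e_j\|<\infty$. Let $t_j$ be independent and uniform on $[-1,1]$. A property is \emph{typical} if, for every such basis and every $V_0\in\cV$, it holds almost surely for $V_0+\sum t_je_j$. A typical property is prevalent, and holds on a dense set.

\begin{Main}\label{A}
For every $m\ge1$ and every $\alpha\in\R\setminus\Q$, acriticality is an open and typical property in $\cV$.
\end{Main}

\begin{cor}\label{class}
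Let $\alpha\in\R\setminus\Q$. For typical $V$ and every $E\in\R$, one of the following holds.
\begin{enumerate}
\item $A^{V-E}$ has no zero Lyapunov exponent.
\item $A^{V-E}$ has an analytic dominated splitting into a uniformly expanded bundle, a center bundle and a uniformly contracted bundle (the outer two may be zero). On a finite cover of $\T$, and after multiplication by $e^{2\pi i\omega x}$ for some $\omega\in\Q$, the center cocycle is conjugate to cocycles arbitrarily close to unitary constants on a fixed strip.
\end{enumerate}
\end{cor}

\subsection{Spectral dichotomy}

We say that $\alpha$ is \emph{Diophantine} if $\operatorname{dist}(q\alpha,\Z)\ge\gamma q^{-\tau}$ for some $\gamma,\tau>0$ and all $q\ge1$. The next result needs neither smallness nor genericity of $V$.

\begin{Main}\label{B}
Let $\alpha$ be Diophantine and $V\in\cV$. Every subcritical energy has a neighborhood on which the spectrum of $H_{V,x}$ is purely absolutely continuous for every $x\in\T$.
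\end{Main}

\begin{Main}\label{C}
For typical $V\in\cV$ and almost every $(\alpha,x)$, the spectrum of $H_{V,x}$ is the union of two disjoint compact sets $\Sigma_-$ and $\Sigma_+$, consisting of subcritical and supercritical energies respectively. It is purely absolutely continuous on $\Sigma_-$, and pure point with exponentially decaying eigenfunctions on $\Sigma_+$. In particular, there is no singular continuous spectrum.
\end{Main}

For $m\ge2$, the direct sum of a subcritical and a supercritical scalar operator can have extended and localized states in the same range of energies. Theorem \ref{C} says that a typical perturbation, however small, destroys this coexistence.

We point out that Theorems \ref{A} and \ref{C} perturb within the Hermitian matrices. For $m\ge2$ we do not prove the analogous statements within the real symmetric potentials. Theorem \ref{B} does apply to them.

\subsection{History and comments}

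Avila, Jitomirskaya and Sadel \cite{AJS} proved that the accelerations are quantized in every dimension. Localization on the strip was proved at large coupling in \cite{BJ,Kl}, and for non-vanishing exponents by Han and Schlag \cite{HS}; the localized half of Theorem \ref{C} rests on their theorem. For $m=1$, Theorem \ref{B} follows from \cite{E92,AJ,A23}. In higher dimension, Wang, Xu and Zhou \cite{WXZ} obtained absolute continuity for certain finite-range operators and almost every phase. Ge, Jitomirskaya and You \cite{GJY} used subcritical centers of arbitrary dimension to prove Cantor spectrum for scalar operators.

The plan of the proof of Theorem \ref{A} is that of \cite{A15}: place each stratum of critical potentials in a hypersurface, and cover the hypersurface by monotone curves. Avila then applies Kotani theory and renormalization \cite{AK06,AK15} to see that almost no point of such a curve is critical. For $m\ge2$ a monotone curve can contain a positive measure set of critical points, as the direct sums above show. We replace this step by an alternative.

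If the equation of the stratum has non-zero differential, the sum of the positive exponents has a corner. By the Thouless formula the integrated density of states is then not Lipschitz, and along a monotone curve this happens only on a null set. If the differential vanishes, the cocycle has an analytic invariant splitting which is not dominated, like the cocycles of non-zero degree in \cite{K01,HPZ}. The splitting produces a complex structure on the normal directions, and this forces codimension two.

For Theorem \ref{B} we use Eliasson's KAM scheme \cite{E92,E01} and, as in \cite{A08}, H\"older continuity of the spectral measures. We do not need to follow rotation numbers. Instead we show that, at distance $\e$ from the real axis, the Green's function is close to a function of complexity $\e^{-o(1)}$. The use of semialgebraic complexity in this subject goes back to \cite{BG}.

\section{Preliminary}

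Let $\T_\delta=\{z\in\C/\Z:|\Im z|<\delta\}$ and $F^\sharp(z)=F(\bar z)^*$. We call $F$ Hermitian if $F^\sharp=F$. For a matrix $M$, $\Re M=(M+M^*)/2$. The letters $K$ and $c$ denote positive constants which may change from line to line. With $J=\left(\begin{smallmatrix}0&-I\\ I&0\end{smallmatrix}\right)$ and $A=A^V$ we have
\begin{equation}\label{sym}
A^\sharp JA=AJA^\sharp=J,\qquad L_j(V,-y)=-L_{2m+1-j}(V,y).
\end{equation}

\subsection{Dominated splittings}

A cocycle is \emph{$j$-dominated at height $y$} if $A(\cdot+iy)$ has a continuous invariant splitting into a bundle of rank $j$ and a complement, the first being expanded uniformly more than the second.

\begin{thm}[{\cite[Theorems 1.2--1.5]{AJS}}]\label{ajs}
Let $\alpha$ be irrational and let $A$ be an analytic $\GL(r,\C)$-cocycle.
\begin{enumerate}
\item $L^j(y)$ is convex and piecewise affine, with slopes in $\frac{2\pi}{r!}\Z$.
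\item $L^j(y)$ is continuous at $(\alpha,A)$, as a function of the frequency and the cocycle.
\item If $L_j(y)>L_{j+1}(y)$, then $A$ is $j$-dominated at height $y$ if and only if $L^j$ is affine near $y$.
\end{enumerate}
\end{thm}

Items 1 and 2 imply \emph{stability of slopes}: if $L^j$ is affine on an open interval, then on any compact subinterval it remains affine, with the same slope, after a small change of $A$ and of the irrational number $\alpha$.

We also use the following standard facts (see \cite{Ru,AJS}). Domination is an open property, and the projections of a dominated splitting are holomorphic in $z$ and in holomorphic parameters. If $\Pi$ is one of these projections at height $y$, the sum of the exponents in its range is real analytic in $A$, with derivative
\begin{equation}\label{der}
\Re\int_{\Im z=y}\tr(\Pi A^{-1}\dot A)\,dz .
\end{equation}
Finally, by unique ergodicity, the norm of $A_n$ on a continuous invariant bundle with top exponent $L$ is at most $e^{nL+o(n)}$, uniformly in the phase \cite{Fu}. The same applies to the inverse cocycle.

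\subsection{Integrated density of states}

The bounded measurable families $G=(G_x)$ of operators on $\ell^2(\Z,\C^m)$ with $G_{x+\alpha}(n,n')=G_x(n+1,n'+1)$ are called covariant. They form a finite von Neumann algebra with trace $\Tr G=\int\tr G_x(0,0)\,dx$. For self-adjoint $G$ put $\cN(G)=\Tr 1_{(-\infty,0)}(G)$. This is the largest trace of a projection on whose range the form of $G$ is negative definite. Hence
\begin{equation}\label{inertia}
G\le G'\ \Rightarrow\ \cN(G)\ge\cN(G'),\qquad \cN(B^*GB)=\cN(G)
\end{equation}
for invertible covariant $B$. The Thouless formula \cite{KS,HP} reads
\begin{equation}\label{thouless}
L^m(V,0)=\Tr\log|H_V| .
\end{equation}
(The Hermitian case follows from the real one by viewing $\C^m$ as $\R^{2m}$.) By Fuglede and Kadison \cite{FK}, $\Tr\log|GG'|=\Tr\log|G|+\Tr\log|G'|$.

We say that $V$ has \emph{finite density} if $\cN(H_V-\e)-\cN(H_V+\e)=O(\e)$ as $\e\to0^+$.

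\subsection{Negligible sets}

A Borel set $Z\subset\cV$ is \emph{negligible} if there is a finite-dimensional space $P\ni I$ of Hermitian trigonometric polynomials such that every slice $Z\cap(V+P)$ has zero Hausdorff measure in dimension $\dim P-1$. We call $V$ \emph{full} if the differences $V(x)-V(x')$, $x,x'\in\T$, span the real space of Hermitian matrices. Fullness is open, and invariant under $V\mapsto V-E$.

\begin{lem}\label{negl}
A typical $V$ is full. If $Z$ is negligible, then a typical $V$ does not belong to $Z+\R I$.
\end{lem}

\begin{proof}
Fix distinct points $x_0,\dots,x_{m^2}$. For large $n$ and any fixed $(t_j)_{j>n}$, the determinant of the $m^2$ vectors $V(x_i)-V(x_0)$ is a non-zero polynomial in $t_1,\dots,t_n$. This proves the first claim. The set $Z+\R I$ is Souslin, hence universally measurable, and it meets every translate of $P$ in a Lebesgue null set. Since $P\subset\operatorname{span}(e_1,\dots,e_n)$ for some $n$, Fubini's theorem gives the second claim.
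\end{proof}

\section{Local results I. close to a critical potential}

In this section $\alpha$ is any irrational number. Our main result is the following.

\begin{thm}\label{crit}
The full critical potentials are contained in a countable union of negligible sets.
\end{thm}

\subsection{Corners and monotone curves}

\begin{lem}\label{corner}
Let $a,b$ be $C^1$ functions near $V\in\cV$ such that $L^m(\cdot,0)\ge\max(a,b)$ and $L^m(V,0)=a(V)=b(V)$. If $V$ has finite density, then $da_V=db_V$.
\end{lem}

\begin{proof}
Suppose not. The $W\in\cV$ that are positive definite on $\T$ form an open set, so one of them satisfies $da_V(W)\ne db_V(W)$. Put $F(t)=L^m(V-tW,0)\ge0$. Bounding $F$ below by $a$ on one side of $0$ and by $b$ on the other, we get
\begin{equation}\label{kink}
F(t)+F(-t)-2F(0)\ge c|t|\qquad\text{for small }t .
\end{equation}
Let $\nu$ be the spectral distribution of $W^{-1/2}H_VW^{-1/2}$ with respect to $\Tr$. By \eqref{thouless} and the Fuglede--Kadison formula,
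\[
F(t)=\Tr\log W+\int\log|t-s|\,d\nu(s).
\]
We use this formula to define $F$ on $\C$. By \eqref{inertia} and finite density,
\[
\nu([-\e,\e))=\cN(H_V-\e W)-\cN(H_V+\e W)=O(\e).
\]
Hence $F(i\e)-F(0)=\frac12\int\log(1+\e^2/s^2)\,d\nu(s)=O(\e)$. On the other hand, $F$ is the Poisson integral of its values on $\R$, so \eqref{kink} gives
\[
F(i\e)-F(0)=\frac1\pi\int_0^\infty\frac{\e\,(F(t)+F(-t)-2F(0))}{t^2+\e^2}\,dt\ge c\e\log\frac1\e-K\e .
\]
This is a contradiction.
\end{proof}

Let $A=A^V$. For Hermitian functions $W$ and $Y$, of sizes $m$ and $2m$, and a real function $\varphi$, consider
\begin{equation}\label{S}
S=(W\oplus0)+Y-A^\sharp Y(\cdot+\alpha)A+\varphi\, iJ .
\end{equation}
Adapting the notion of \cite{AK15}, we call $W$ \emph{monotone at $V$} if $S$ is positive definite on $\T$ for some continuous $Y$ and $\varphi$. This condition is $C^0$-open in $(V,W)$ and convex in $W$.

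\begin{lem}\label{mono}
Let $V_t$ be a $C^1$ curve in $\cV$ such that $\dot V_t$ is monotone at $V_t$ for all $t$. Then $V_t$ has finite density for almost every $t$.
\end{lem}

\begin{proof}
Fix $t$, put $H=H_{V_t}$ and $W=\dot V_t$, and take $S>0$ as in \eqref{S}. Let $x_n=x+n\alpha$. For $u\in\ell^2$ put $U_n=(u_n,u_{n-1})$, so that
\begin{equation}\label{first}
U_{n+1}-A(x_n)U_n=((Hu)_n,0).
\end{equation}
We insert this in $\sum_n\langle S(x_n)U_n,U_n\rangle\ge2c\|u\|^2$. The terms with $Y$ telescope, except for those containing $Hu$. Therefore
\[
W+\Xi+B^*H+HB\ge2c
\]
for some bounded covariant $B$. Here the only non-zero entries of $\Xi$ are $\Xi(n,n-1)=-i\varphi(x_n)$ and $\Xi(n-1,n)=i\varphi(x_n)$.

Let $G_s$ be obtained from $H_{V_{t+s}}$ by multiplying the entries $(n,n-1)$ and $(n-1,n)$ by $e^{\mp is\varphi(x_n)}$. For each $x$ the two operators are conjugate by a diagonal unitary operator. So $\cN(G_s)=p(t+s)$, where $p(t)=\cN(H_{V_t})$. Moreover,
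\[
(1+sB)^*G_s(1+sB)=H+s(W+\Xi+B^*H+HB)+o(s).
\]
By \eqref{inertia}, for small $s>0$,
\[
p(t+s)\le\cN(H+cs)\le p(t)\le\cN(H-cs)\le p(t-s).
\]
Since this holds at every $t$, the function $p$ is non-increasing. It has a finite derivative almost everywhere, and at such a point the last inequalities give finite density.
\end{proof}

Let $\fg$ be the real space of analytic Hermitian $2m\times2m$ matrix functions on $\T$. The next lemma shows that potentials account for all of $\fg$. For $m=1$, compare \cite{A15}.

\begin{lem}\label{control}
If $V$ is full, every $S\in\fg$ has the form \eqref{S} with $W,Y,\varphi$ analytic on $\T$.
\end{lem}

\begin{proof}
Fix $x$. We claim that $iJ$ and the matrices $A_n(x)^*(W\oplus0)A_n(x)$, with $n\ge0$ and $W$ Hermitian, span all Hermitian matrices. Let $\Omega$ be Hermitian and orthogonal to them. Then
\[
A_n(x)\Omega A_n(x)^*=\begin{pmatrix}0&Z_n\\ Z_n^*&Q_n\end{pmatrix},\qquad n\ge0 .
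\]
Passing from $n$ to $n+1$ gives
\[
Q_{n+1}=0,\qquad Z_{n+1}=-Z_n^*,\qquad V(x_n)Z_n+Z_n^*V(x_n)+Q_n=0 .
\]
Thus $V(x_n)Z_0+Z_0^*V(x_n)=0$ for even $n\ge2$. These points are dense and $V$ is full, so $MZ_0+Z_0^*M=0$ for every Hermitian $M$. Taking $M=I$ gives $Z_0^*=-Z_0$. Then $Z_0$ commutes with every $M$, so it is an imaginary scalar, and $Q_0=0$. Hence $\Omega\in\R\, iJ$, and $\Omega=0$.

By compactness there is $n$ such that
\[
\Theta_x:(W_0,\dots,W_n,\varphi)\mapsto\sum_{j=0}^nA_j(x)^*(W_j\oplus0)A_j(x)+\varphi\, iJ
\]
is onto for all $x$. Apply the analytic right inverse $\Theta_x^*(\Theta_x\Theta_x^*)^{-1}$ to $S(x)$. By telescoping, $A_j^\sharp(W_j\oplus0)A_j$ differs from $W_j(\cdot-j\alpha)\oplus0$ by a term $Y-A^\sharp Y(\cdot+\alpha)A$. So we can take $W=\sum_jW_j(\cdot-j\alpha)$.
\end{proof}

\subsection{The equation of a stratum}\label{strata}

Let $\iota(V)$ be the sum over $j$ of the jumps of $\partial_yL^j(V,y)$ at $y=0$. A \emph{stratum} is the set of full critical potentials with given $k(V)$ and $\iota(V)$. By Theorem \ref{ajs} there are countably many strata, and they are Borel sets.

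Let $V$ belong to a stratum $Z$, and let $k=k(V)$. Choose $y_0>0$ so that every $L^j(V,\cdot)$ is affine on $[0,3y_0]$ and on $[-3y_0,0]$. Let $l$ be the largest index with $L_l\equiv L_{k+1}$ on $[0,3y_0]$. Then $k<l\le2m-k$. Two ordered affine functions that are not identical differ at every interior point. So, by Theorem \ref{ajs}, on the annulus $0<\Im z<3y_0$ we have a holomorphic dominated splitting
\[
I=\Pi^++\Pi+\Pi^- ,
\]
listed from fastest to slowest, of ranks $k$, $l-k$ and $2m-l$. The outer projections may vanish.

At height $y_0$ this splitting persists for $V'$ near $V$, so the functions
\[
a_j(V')=L^j(V',y_0)-y_0\,\partial_yL^j(V,y_0),\qquad j=k,l,
\]
are real analytic near $V$. By stability of slopes and convexity,
\begin{equation}\label{support}
L^m(V',0)\ge L^j(V',0)\ge a_j(V'),\qquad j=k,l .
\end{equation}
Suppose moreover that $V'\in Z$. The slopes for $V'$ at $\pm2y_0$ are those for $V$, and $\iota(V')=\iota(V)$. Hence every $L^j(V',\cdot)$ is affine on $[0,2y_0]$, with the same slope as $L^j(V,\cdot)$. Since $k(V')=k$, the index $l$ is the same for $V'$, and equality holds throughout \eqref{support}. In particular,
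\[
f:=a_l-a_k\quad\text{vanishes on $Z$ near $V$.}
\]

For $S\in\fg$ and any small $y>0$, put
\[
\ell_V(S)=\Re\int_{\Im z=y}\tr(\Gamma S)\,dz,\qquad \Gamma=\Pi J .
\]
By \eqref{sym},
\begin{equation}\label{Gamma}
A\Gamma A^\sharp=\Gamma(\cdot+\alpha),\qquad \Gamma J\Gamma=-\Gamma,\qquad \tr(\Gamma J)=k-l .
\end{equation}
Therefore $\ell_V(S)=\ell_V(W\oplus0)$ whenever \eqref{S} holds with analytic data. A variation $W$ of the potential gives $A^{-1}\dot A=J(W\oplus0)$, so \eqref{der} gives
\begin{equation}\label{df}
df_V(W)=\ell_V(W\oplus0).
\end{equation}

We call a holomorphic matrix function $F$ on an annulus $0<\Im z<\delta$ \emph{removable} if $\Re\int\tr(FS)\,dz=0$ for all Hermitian trigonometric polynomials $S$. This means that $\hat F(-n)=-\hat F(n)^*$ for all $n$. Equivalently, $F$ extends holomorphically to $\T_\delta$ with $F^\sharp=-F$. Thus $\ell_V=0$ if and only if $\Gamma$ is removable.

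\begin{lem}\label{sign}
If $\ell_V\ne0$, then $\ell_V$ takes both positive and negative values on positive definite elements of $\fg$.
\end{lem}

\begin{proof}
Suppose that $\ell_V\ge0$ on such elements; we show that $\ell_V=0$. For the other sign, replace $(\Gamma,J)$ by $(-\Gamma,-J)$ below.

The matrices $D_n=\frac12(\hat\Gamma(n)+\hat\Gamma(-n)^*)$ are the Fourier coefficients of a positive matrix measure $D$. Put $\Phi(z)=D_0+2\sum_{n>0}D_ne^{2\pi inz}$ for $\Im z>0$. Then $\Re\Phi\ge0$ is the Poisson integral of $D$. Moreover $\Gamma=\Phi+R$, where
\[
R(z)=\tfrac12(\hat\Gamma(0)-\hat\Gamma(0)^*)+\sum_{n>0}\big(\hat\Gamma(-n)e^{-2\pi inz}-\hat\Gamma(-n)^*e^{2\pi inz}\big)
\]
is holomorphic near $\T$ and anti-Hermitian on $\T$. So $\Gamma$ and $\Pi$ have boundary values almost everywhere, and $\Re\Gamma(x)\ge0$ is the density of $D$. We must show that $D=0$.

\emph{The absolutely continuous part.} The number $\langle\Gamma(x)v,v\rangle=\langle Jv,\Pi(x)^*v\rangle$ has zero real part if $v$ lies in the kernel or in the range of the projection $\Pi(x)^*$. Since $\Re\Gamma(x)\ge0$, it annihilates both spaces. Hence $\Re\Gamma(x)=0$ almost everywhere.

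\emph{The singular part.} Now $M(x)=i\Gamma(x)$ is Hermitian almost everywhere. By \eqref{Gamma}, $M(iJ)M=M$, so its non-zero eigenvalues have modulus at least $1$. By \eqref{Gamma} and ergodicity, the number $q$ of its negative eigenvalues is almost everywhere constant.

Fix $x_0\in\T$ and an open arc around $x_0$ on which $\|R-R(x_0)\|<1/4$. For $\lambda\in(1/4,3/4)$ put
\[
M_\lambda(z)=i\Phi(z)+iR(x_0)+\lambda .
\]
Almost everywhere on the arc, $M_\lambda$ is Hermitian and invertible, with $q$ negative eigenvalues. For $\Im z>0$ its eigenvalues lie in the closed upper half-plane. They are non-zero. Indeed, $M_\lambda(z)v=0$ implies $\langle\Re\Phi(z)v,v\rangle=0$, hence $Dv=0$ and $\Phi v\equiv0$; then $M_\lambda v\equiv0$, so $v=0$.

Thus $\tr\log M_\lambda$ is holomorphic, if the logarithm is cut along the negative imaginary axis. Its imaginary part is bounded, and equals $\pi q$ almost everywhere on the arc. By Schwarz reflection it extends across the arc, so $\det M_\lambda$ is bounded near $x_0$. Interpolating in $\lambda$, all coefficients of the polynomial $\lambda\mapsto\det M_\lambda$ are bounded near $x_0$. In particular $\tr\Phi$ is bounded there, and $D$ has no singular part near $x_0$.
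\end{proof}

\subsection{The degenerate case}

For $V'$ near $V$, let $\Pi_{V'}$ be the continuation of $\Pi$ at height $y_0$.

\begin{lem}\label{split}
Let $V\in Z$ and $\ell_V=0$. There are trigonometric polynomials $S_1,S_2\in\fg$ such that the differentials at $V$ of
\[
\psi_i(V')=\Re\int_{\Im z=y_0}\tr(\Pi_{V'}JS_i)\,dz,\qquad i=1,2,
\]
are linearly independent on the trigonometric polynomials in $\cV$.
\end{lem}

\begin{proof}
Since $\Gamma$ is removable, $\Pi$ extends to an invariant projection on $\T_{3y_0}$, with $\Pi J=J\Pi^\sharp$. Put $\cT Y=A^{-1}Y(\cdot+\alpha)A$. For a variation $\dot A=AX$, with $X$ analytic, the variation $\dot\Pi[X]$ of $\Pi$ at small positive heights satisfies
\begin{equation}\label{coh}
\dot\Pi-\cT\dot\Pi=[\Pi,X],\qquad \Pi\dot\Pi\Pi=(I-\Pi)\dot\Pi(I-\Pi)=0 .
\end{equation}
By domination, \eqref{coh} has a unique continuous solution at each such height, and it depends continuously on $X$. Let
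\[
\fn=\{S\in\fg:\ \dot\Pi[JS]J\text{ is removable}\}.
\]

\emph{Step 1. Trivial directions.} If $JS$ commutes with $\Pi$, then $\dot\Pi[JS]=0$ and $S\in\fn$. This applies to $S=\varphi\, iJ$. If $S=Y-A^\sharp Y(\cdot+\alpha)A$ with $Y\in\fg$, then $JS=JY-\cT(JY)$. So $\dot\Pi[JS]J=[\Pi,JY]J=\Gamma YJ-JY\Gamma$, which is removable, and again $S\in\fn$.

\emph{Step 2. The dimension of $\fg/\fn$ is not one.} The function $g=I+(i-1)\Pi$ satisfies $gJg^\sharp=J$ and $\cT g=g$. Define $\mathcal J:\fg\to\fg$ by $\mathcal JS=(g^\sharp)^{-1}Sg^{-1}$. Then $J\,\mathcal JS=g(JS)g^{-1}$, and
\[
\dot\Pi[J\,\mathcal JS]J=g\,\dot\Pi[JS]J\,g^\sharp .
\]
So $\mathcal J$ preserves $\fn$. As $g^2=I-2\Pi$, the function $J(S+\mathcal J^2S)$ commutes with $\Pi$. By Step 1, $\mathcal J^2=-1$ on $\fg/\fn$. Hence this real space has a complex structure.

\emph{Step 3. $\fn\ne\fg$.} Suppose that $\fn=\fg$. By complex linearity, $\dot\Pi[X]$ extends holomorphically to $\T_{3y_0}$ for every trigonometric polynomial $X$. Then $Y=-(I-\Pi)\dot\Pi[X]\Pi$ solves $Y-\cT Y=(I-\Pi)X\Pi$ on $\T_{3y_0}$.

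By \eqref{sym}, the projections $J(\Pi^-)^\sharp J^{-1}$, $\Pi$, $J(\Pi^+)^\sharp J^{-1}$ form a dominated splitting at height $-y_0$. We denote them again by $\Pi^+,\Pi,\Pi^-$. On both circles $\Im z=\pm y_0$, uniqueness gives
\[
Y=\sum_{n\ge0}\cT^n(\Pi^+X\Pi)-\sum_{n<0}\cT^n(\Pi^-X\Pi).
\]
Take $X=e^{2\pi ipz}X_0$, with $p\in\Z$ and $X_0$ constant. On both circles,
\[
e^{-2\pi ipz}Y=\sum_{n\in\Z}e^{2\pi inp\alpha}\Psi_n,\qquad
\Psi_n=\begin{cases}\Pi^+A_n^{-1}X_0A_n\Pi,&n\ge0,\\ -\Pi^-A_n^{-1}X_0A_n\Pi,&n<0,\end{cases}
\]
and $\|\Psi_n\|\le Ke^{-c|n|}\|X_0\|$. Fix $s\in\Z$, and let $d_n$ be the difference of the integrals of $\Psi_ne^{-2\pi isz}\,dz$ over the two circles. By Cauchy's theorem, $\sum_nd_ne^{2\pi inp\alpha}=0$ for all $p$. The points $p\alpha$ are dense, so every $d_n$ vanishes. Hence $\Psi_n$ extends holomorphically to the strip between the circles. By the maximum principle it obeys the same bound there.

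For a vector $w$ and an orthonormal basis $(v_j)$ we have $\sum_j\Pi^+(wv_j^*)\Pi v_j=(l-k)\Pi^+w$. So the case $n=0$ shows that $\Pi^+$, and hence $\Pi^-$, extends across $\T$. Taking the supremum over $\|X_0\|\le1$, we get on $\T$, for $n>0$,
\[
\|\Pi^+A_n^{-1}\|\,\|A_n\Pi\|+\|\Pi^-A_{-n}^{-1}\|\,\|A_{-n}\Pi\|\le Ke^{-cn}.
\]
Thus the splitting is dominated at height $0$. Therefore $L^k$ is affine near $0$, and $\Pi$ carries all the zero exponents, that is, $l=2m-k$. The functions $L_j$, $k<j\le2m-k$, are one and the same linear function for small $y\ge0$. By \eqref{sym} they equal this function for small $y\le0$ too. So $V$ is subcritical, a contradiction.

\emph{Conclusion.} By Steps 2 and 3, $\dim\fg/\fn\ge2$. So there are trigonometric polynomials $S_1,S_2$ for which the functionals $S\mapsto\Re\int\tr(\dot\Pi[JS]JS_i)\,dz$ are independent on $\fg$. By Step 1 and Lemma \ref{control}, they are independent on the analytic functions $W\oplus0$. Truncating Fourier series, we may take $W$ to be a trigonometric polynomial. For such $W$ their values are $d\psi_i(W)$.
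\end{proof}

\subsection{Proof of Theorem \ref{crit}}

Fix a stratum $Z$, and let $Z_0=\{V\in Z:\ell_V=0\}$. Since $\cV$ is separable, it suffices to cover each of $Z_0$ and $Z\setminus Z_0$, near any of its points, by a negligible set.

\emph{Case 1. $V\in Z_0$.} Take $\psi_1,\psi_2$ from Lemma \ref{split}. Let $P$ be spanned by $I$ and two trigonometric polynomials on which $d\psi_1,d\psi_2$ are independent. By Section \ref{strata}, $\psi_i(V')=\ell_{V'}(S_i)$ for $V'\in Z$ near $V$. So near $V$, the set $Z_0$ lies in $\{\psi_1=\psi_2=0\}$. There this set meets each translate of $P$ in a submanifold of codimension two, so it is negligible.

\emph{Case 2. $V\in Z\setminus Z_0$.} By Lemmas \ref{sign} and \ref{control}, there are analytic $W_\pm$, monotone at $V$, with $\pm\ell_V(W_\pm\oplus0)>0$. Truncating Fourier series, we may assume that they are trigonometric polynomials. By \eqref{df}, some convex combination $W$ satisfies $df_V(W)=0$. It is monotone, and by openness we may assume $W\ne0$. Let $P=\operatorname{span}(I,W,W_+)$, and consider the vector field
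\[
\xi(V')=W-\frac{df_{V'}(W)}{df_{V'}(W_+)}\,W_+ .
\]
On a small neighborhood $\cU$ of $V$ we have $df_{V'}(W_+)\neq0$, and $\xi(V')$ is non-zero and monotone at $V'$. The field is tangent to the translates of $P$ and to the level sets of $f$.

By \eqref{support} and Lemma \ref{corner}, no point of $Z\cap\cU$ has finite density. By Lemma \ref{mono}, $Z\cap\cU$ therefore meets each orbit of $\xi$ in a null set. In each translate of $P$, the set $Z\cap\cU$ lies in the smooth hypersurface $\{f=0\}$, which is foliated by these orbits. By Fubini's theorem it has measure zero in this hypersurface. So $Z\cap\cU$ is negligible. \qed

\section{Local results II. close to a subcritical energy}\label{sub}

Let $V$ be subcritical, $k=k(V)$ and $r=2m-2k$. By Theorem \ref{ajs}, for $z$ near $\T$ and small complex $E$, the cocycle $A(z,E)=A^{V-E}(z)$ has a holomorphic dominated splitting $I=\Pi^u+\Pi^c+\Pi^s$ of ranks $k,r,k$. The outer bundles are uniformly expanded and contracted. Our main result in this section is the following.

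\begin{thm}\label{center}
Let $\alpha$ be Diophantine. There are an open interval $\cI\ni0$ and a function $\Lambda=\Lambda(\e)=\e^{-o(1)}\ge1$ with the following property. For $x\in\R$, $E_*\in\cI$ and small $\e>0$, there are holomorphic matrix functions $R_n,R_n'$ $(n\in\Z)$ and $C_*$ on the disc $|E-E_*|<1/\Lambda$ such that, with $x_n=x+n\alpha$,
\begin{gather*}
R_nR_n'=I_r,\qquad R_n'R_n=\Pi^c(x_n,E),\qquad \|R_n\|,\|R_n'\|\le\Lambda,\qquad\|C_*\|\le4,\\
\|R_{n+1}A(x_n,E)R_n'-C_*\|\le\e^{10}.
\end{gather*}
\end{thm}

\subsection{Conjugation close to a constant}

We first need to enter the perturbative regime. Statements of this kind are proved in \cite{A10,A23} for $\SL(2,\R)$, in \cite{HPZ} for $\SO(3,\R)$ and in \cite{GJY} for unitary centers. We do not need to preserve a real structure, and we give a direct argument. It uses the classical Lyapunov metric and the Wiener--Masani theorem \cite{WM}: a positive matrix function on the unit circle, bounded with bounded inverse, equals $B^*B$ almost everywhere for some $B$ with $B^{\pm1}\in H^\infty$, and $B$ is unique up to a constant unitary left factor.

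\begin{lem}\label{ar}
Let $\alpha$ be irrational, and let $C$ be holomorphic and invertible near the closure of $\T_\delta$, with all exponents zero at heights $\pm\delta$. For every $\eta>0$ there are a holomorphic $B:\T_\delta\to\GL(r,\C)$ and a unitary matrix $U$ such that $\|B(\cdot+\alpha)CB^{-1}-U\|\le\eta$ on $\T_{\delta/2}$.
\end{lem}

\begin{proof}
For $t>0$ the series $\varrho=\sum_{n\in\Z}e^{-2t|n|}C_n^*C_n\ge I$ converges uniformly on the lines $\Im z=\pm\delta$. It satisfies
\[
e^{-2t}\varrho\le C^*\varrho(\cdot+\alpha)C\le e^{2t}\varrho .
\]
The strip $\{z\in\C:|\Im z|<\delta\}$ is conformally a disc. So $\varrho=B_t^*B_t$, with $B_t^{\pm1}$ bounded and holomorphic on the strip. By uniqueness, $B_t(z+1)=U_tB_t(z)$ with $U_t$ unitary. Put $C^t=B_t(\cdot+\alpha)CB_t^{-1}$. Then $C^t(z+1)=U_tC^t(z)U_t^{-1}$. Also $\|(C^t)^{\pm1}\|\le e^t$ on the boundary, hence on the strip.

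Let $t\to0$ along a sequence such that $U_t\to U_0$ and $C^t$ converges locally uniformly. The limit is holomorphic with unitary values, so it is a constant $C^0$. It commutes with $U_0$. Using a branch of the logarithm near the spectrum of $U_0$, put $X_t=\log U_t\to X_0$. Then $B=e^{-zX_t}B_t$ is $1$-periodic, and
\[
B(z+\alpha)C(z)B(z)^{-1}=e^{-(z+\alpha)X_t}C^t(z)e^{zX_t}\longrightarrow e^{-\alpha X_0}C^0
\]
uniformly for $0\le\Re z\le1$, $|\Im z|\le\delta/2$. The limit is unitary.
\end{proof}

\subsection{The iteration scheme}

The following is Eliasson's scheme \cite{E01}, with the energy kept as a holomorphic variable. The point is that the discs of energies shrink much more slowly than the errors.

\begin{prop}\label{kam}
Let $\alpha$ be Diophantine, $r\ge1$ and $0<\delta\le1$. There are $\eta>0$ and $\Lambda(\e)=\e^{-o(1)}$ with the following property. Let $C(z,E)$ be holomorphic on $\T_\delta\times\{|E-E_*|<\rho\}$, and within $\eta$ of a unitary constant. For small $\e$ there are $B(z,E)$ and $C_*(E)$, holomorphic for $z$ near $\T$ and $|E-E_*|<\rho/\Lambda$, such that for real $z$
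\[
\|B^{\pm1}\|\le\Lambda,\qquad\|C_*\|\le4,\qquad\|B(\cdot+\alpha)CB^{-1}-C_*\|\le\e^{10}.
\]
\end{prop}

\begin{proof}
Write $e(t)=e^{2\pi it}$, and put
\[
\e_n=\eta^{(3/2)^n},\qquad h_n=\delta(200r)^{-n},\qquad N_n=\lceil h_n^{-1}\log(1/\e_n)\rceil .
\]
The constants $K$ below depend only on $\alpha$ and $r$. For any such $K$, we have $N_n^K\le\e_n^{-1/(10r)}$ for all $n$ if $\eta$ is small.

Suppose that at step $n$ the cocycle is $M(E)+F(z,E)$ on $\T_{h_n}\times\{|E-E_*|<\rho_n\}$, where $\|F\|\le\e_n$, $\|M^{\pm1}\|\le4$, and the eigenvalues $\lambda_1,\dots,\lambda_r$ of $M(E_*)$ have moduli in $[\frac12,\frac32]$. Write $N=N_n$.

\emph{Resonances.} Let $\sigma=cN^{-\tau}$. Call $(i,j,p)$ resonant if $|p|\le N$ and $|\lambda_ie(p\alpha)-\lambda_j|<\sigma$, and in this case join $i$ to $j$. Along a spanning forest of this graph, choose integers $p_i$ with $|p_i|\le rN$ so that the numbers $\lambda_ie(p_i\alpha)$ in each component are within $r\sigma$ of one another. For a resonant triple we get $|e((p-p_i+p_j)\alpha)-1|\le2(r+1)\sigma$. If $c$ is small, the Diophantine condition forces
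\begin{equation}\label{res}
p=p_i-p_j .
\end{equation}
In particular $|\lambda_i-\lambda_j|\ge\sigma$ if $p_i\ne p_j$.

Shrink the disc by a factor $N^{-K}$, so that the eigenvalues of $M(E)$ move by less than $\sigma/10$. Let $P_a(E)$ be the Riesz projection of $M(E)$ for the eigenvalues with $p_i=a$. It is holomorphic, and $\|P_a\|\le N^K$.

\emph{Non-resonant terms.} On the space of matrices $Y=P_aYP_b$, consider the operator $Y\mapsto e(p\alpha)YM-MY$. If $|p|\le N$ and $p\ne b-a$, its eigenvalues have modulus at least $\sigma/2$, by \eqref{res}. So its inverse has norm at most $N^K$. On $\T_{h_n/2}$, the modes of $F$ with $|p|>N$ contribute $O(N^K\e_n^2)$. Hence a conjugation $I+Y(z,E)$, with $\|Y\|\le N^K\e_n$, brings the cocycle on $\T_{h_n/2}$ to
\[
M+\sum_{|b-a|\le N}P_a\hat F(b-a)P_b\,e((b-a)z)+O(N^K\e_n^2).
\]

\emph{Rotation.} We now conjugate by $\sum_ae(az)P_a$. This map and its inverse are bounded by $N^K$ on $\T$, and by $N^K\e_n^{-1/10}$ on $\T_{h_{n+1}}$. On the latter strip the cocycle becomes $M'(E)+O(N^K\e_n^{9/5})$, where
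\[
M'=\sum_ae(a\alpha)P_aM+O(N^K\e_n)
\]
does not depend on $z$. The moduli of the eigenvalues at $E_*$ change by at most $N^K\e_n^{1/r}$. The sum of these changes over $n$ is less than $1/2$, so the moduli stay in $[\frac12,\frac32]$.

\emph{Normalization.} We have $\|M'\|\le N^K$. A Schur triangularization and a diagonal scaling bring $M'(E_*)$ within $1/10$ of a diagonal matrix. This constant conjugation and its inverse are bounded by $N^K$. Shrink the disc by another factor $N^{-K}$, so that the new constant part varies by less than $1/10$. Then this part and its inverse are bounded by $4$, and the error is at most $N^K\e_n^{9/5}\le\e_{n+1}$. This completes the step.

After $n$ steps, $\rho/\rho_n$ and the norms on $\T$ of the conjugation and its inverse are at most $\prod_{j<n}N_j^K=e^{O(n^2)}$. The first $n$ with $\e_n\le\e^{10}$ is $O(\log\log(1/\e))$, so this bound is $\e^{-o(1)}$.
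\end{proof}

\subsection{Proof of Theorem \ref{center}}

Holomorphic vector bundles over the product of an annulus and a disc are trivial \cite{Gr}. So $\Pi^c=Q'Q$ with $Q,Q'$ holomorphic and $QQ'=I_r$. For $E=0$, the center exponents are ordered linear functions of $y$ on a two-sided neighborhood of $0$. So they all equal $2\pi\omega y$, for one $\omega\in\Q$. Let $b\ge1$ be an integer with $b\omega\in\Z$. Then
\[
C(z,E)=e^{2\pi i\omega z}\,Q(z+\alpha,E)A(z,E)Q'(z,E)
\]
is a cocycle over $\C/b\Z$, and $C(\cdot,0)$ has zero exponents at all small heights. Rescaling $z$ by $b$, we can apply Lemma \ref{ar} to $C(\cdot,0)$. Up to this point $\alpha$ need only be irrational.

By continuity, the conjugation given by Lemma \ref{ar} brings $C(\cdot,E)$ into the range of Proposition \ref{kam}, for the Diophantine frequency $\alpha/b$, for all $|E|<2\rho$ with some $\rho>0$. Let $\cI=(-\rho,\rho)$. For $E_*\in\cI$, let $B$ be the composition of the two conjugations. Define unimodular numbers by $\theta_0=1$ and $\theta_{n+1}=e^{2\pi i\omega x_n}\theta_n$. Then
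\[
R_n=\theta_n(BQ)(x_n,\cdot),\qquad R_n'=\theta_n^{-1}(Q'B^{-1})(x_n,\cdot)
\]
have the required properties, after multiplying $\Lambda$ by a constant. \qed

\section{Proof of main results}

\subsection{Proof of Theorem \ref{A} and Corollary \ref{class}}\label{open}

Hyperbolicity is open, by continuity of the exponents. Let $V$ be subcritical and $k=k(V)$. For $V'$ near $V$ we have $k(V')\ge k$. By stability of slopes, $L^j(V',\cdot)$ is affine near $0$ for $k\le j\le2m-k$. So $V'$ is subcritical or hyperbolic. Hence the critical potentials form a closed set. Energies with $|E|>\|V\|+3$ are hyperbolic, so acriticality is open by compactness. The same argument shows that it is open in $(\alpha,V)\in(\R\setminus\Q)\times\cV$.

By Lemma \ref{negl} and Theorem \ref{crit}, a typical $V$ is full, and the line $V+\R I$ contains no full critical potential. Every point of this line is full, so $V$ is acritical. This proves Theorem \ref{A}. Corollary \ref{class} follows from the splitting at the beginning of Section \ref{sub} and the first paragraph of the proof of Theorem \ref{center}. \qed

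\subsection{Proof of Theorem \ref{B}}

We may assume that the subcritical energy is $0$. Fix $x$, and let $H=H_{V,x}$ and $\mu(\cdot)=\tr 1_{(\cdot)}(H)(0,0)$. Changing the site amounts to changing $x$. So it suffices to show that $\mu$ is absolutely continuous on the interval $\cI$ of Theorem \ref{center}. We verify the two hypotheses of Lemma \ref{ac}.

On $\ell^2(\Z,\C^{2m})$ define $(\cD_E\phi)_n=\phi_{n+1}-A(x_n,E)\phi_n$. If $\phi_n=(u_n,w_n)$, the equation $\cD_E\phi=(v,v')$ reads
\[
w_{n+1}=u_n+v_n',\qquad ((H-E)u)_n=v_n-v_{n-1}' .
\]
So $\cD_E$ is invertible exactly when $H-E$ is. In that case $(H-E)^{-1}(0,0)$ is the upper left block of $\cD_E^{-1}(0,0)$. For $\Im E=\e$ we have $\|\cD_E^{-1}\|\le K/\e$. The operator $\cD_E$ splits along $\Pi^u,\Pi^c,\Pi^s$, and its two outer parts have uniformly bounded inverses for all small $E$.

\emph{H\"older continuity.} Let $E_*\in\cI$, and let $u$ be a unit vector in the range of $1_{[E_*-\e,E_*+\e]}(H)$. Put $U_n=(u_n,u_{n-1})$. By \eqref{first}, $\|\cD_{E_*}U\|\le\e$. So the unstable and stable components of $U$ are $O(\e)$. The sequence $\phi_n=R_n(E_*)U_n$ satisfies
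\[
\|\phi\|\le2\Lambda,\qquad\|\phi_{\cdot+1}-C_*\phi\|\le K\Lambda\e .
\]
We bound $|\phi_0|$ by the integral of $|\hat\phi|$ over the unit circle. The points within $\vartheta$ of the spectrum of $C_*$ have measure at most $K\vartheta$. At any other point $\lambda$, we have $\|(\lambda-C_*)^{-1}\|\le K\vartheta^{-r}$. By the Cauchy--Schwarz inequality,
\[
|\phi_0|\le K\Lambda(\vartheta^{1/2}+\e\vartheta^{-r}).
\]
Taking $\vartheta=\e^{1/(r+1)}$ gives $|u_0|^2\le K\Lambda^4\e^{1/(r+1)}$. Since $r\le 2m$, for small $\e$ we obtain
\[
\mu([E_*-\e,E_*+\e])\le m\sup_u|u_0|^2\le\e^{1/(2m+2)} .
\]

\emph{Complexity.} Let $g(E)=\tr(H-E)^{-1}(0,0)$. Fix $E_*\in\cI$, and consider $E=t+i\e$ with $|t-E_*|\le1/(4\Lambda)$. In the coordinates $R_n$, the center part of $\cD_E$ is
\[
(\cD^c\phi)_n=\phi_{n+1}-R_{n+1}A(x_n,E)R_n'\phi_n ,
\]
and $\|(\cD^c)^{-1}\|\le K\Lambda^2/\e$. The outer parts contribute $-A(x_0,E)^{-1}\Pi^u(x_1,E)$ to $\cD_E^{-1}(0,0)$. Therefore
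\[
g=g_0+\tr\big(R\,(\cD^c)^{-1}(0,0)\big),\qquad R=R_1(I\oplus0)R_0',
\]
where $g_0$ and $R$ are holomorphic and bounded by $K\Lambda^2$ on $|E-E_*|<1/\Lambda$. On the disc of half this radius, approximate $g_0,R,C_*$ within $\e^{10}$ by Taylor polynomials $\tilde g_0,\tilde R,\tilde C$ of degree $O(\log(1/\e))$.

The operator $\phi\mapsto\phi_{\cdot+1}-\tilde C\phi$ differs from $\cD^c$ by at most $2\e^{10}$. So it is invertible, and its inverse differs from $(\cD^c)^{-1}$ by $O(\Lambda^4\e^8)$. In particular $\tilde C$ has no eigenvalue of modulus one. The $(0,0)$ entry of this inverse is $\chi(\tilde C)$. Here $\chi(M)$ equals $-M^{-1}$ on the generalized eigenspaces of $M$ with eigenvalues outside the unit circle, and $0$ on the others. Thus, for small $\e$,
\[
|g(t+i\e)-\tilde g(t)|\le\e,\qquad \tilde g(t)=\big(\tilde g_0+\tr(\tilde R\,\chi(\tilde C))\big)(t+i\e).
\]

By the Tarski--Seidenberg theorem, $\chi$ is semialgebraic. So the condition $\Im\tilde g>s$ is a Boolean combination of sign conditions on finitely many polynomials in $s$ and the real coordinates of $\tilde g_0,\tilde R,\tilde C$. These polynomials depend only on $r$. After substitution they have degree $O(\log(1/\e))$ in $t$. Hence, for every $s$, the set $\{t:\Im\tilde g(t)>s\}$ is a union of $O(\log(1/\e))$ intervals.

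Divide $\cI$ into $O(\Lambda)$ intervals of the above kind, and put $\tilde p_\e=\pi^{-1}\Im\tilde g$ on each. This function is within $\e$ of the Poisson integral of $\mu$, and each of its superlevel sets is a union of $\e^{-o(1)}$ intervals. Lemma \ref{ac} completes the proof. \qed

\subsection{Proof of Theorem \ref{C}}

We use the following case of the localization theorem of Han and Schlag.

\begin{thm}[\cite{HS}]\label{loc}
Let $V\in\cV$. For almost every $(\alpha,x)$, the operator $H_{V,x}$ has pure point spectrum, with exponentially decaying eigenfunctions, in $\{E:L_m(V-E,0)>0\}$.
\end{thm}

By Theorem \ref{A}, the joint openness in Section \ref{open} and Fubini's theorem, a typical $V$ is acritical for almost every $\alpha$. For such $\alpha$, the spectrum $\Sigma$ is the disjoint union of its subcritical part $\Sigma_-$ and its supercritical part $\Sigma_+$. The set $\Sigma_+$ is open in $\Sigma$, by continuity of $L_m$.

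For $E$ near a point of $\Sigma_-$, the function $L^m(V-E,\cdot)$ is affine near $0$. If such an $E$ is hyperbolic, the cocycle is $m$-dominated by Theorem \ref{ajs}, hence uniformly hyperbolic. Then $\cD_E$ is invertible and $E\notin\Sigma$. So $\Sigma_-$ is also open in $\Sigma$, and both sets are compact. Almost every $\alpha$ is Diophantine, so Theorems \ref{B} and \ref{loc} give the spectral types. \qed

\appendix
\section{A criterion for absolute continuity}

Let $P_\e$ be the Poisson kernel on $\R$.

\begin{lem}\label{ac}
Let $\mu$ be a finite positive measure on $\R$, let $p_\e=\mu*P_\e$, and let $\cI$ be a bounded open interval. Assume that
\begin{enumerate}
\item $\mu(\Delta)\le K|\Delta|^\kappa$ for some $\kappa\in(0,1]$ and all intervals $\Delta\subset\cI$;
\item for each small $\e$ there is a real function $\tilde p_\e$ on $\cI$ with $|\tilde p_\e-p_\e|\le\e$, such that every set $\{\tilde p_\e>s\}$ is a union of at most $D=\e^{-o(1)}$ intervals.
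\end{enumerate}
Then $\mu$ is absolutely continuous on $\cI$.
\end{lem}

\begin{proof}
Fix intervals $\cI''\Subset\cI'\Subset\cI$. By the first assumption, $\int_\Delta p_\e\le K|\Delta|^\kappa$ for intervals $\Delta\subset\cI'$. Put $T=\e^{-1/4}$ and
\[
w=1_{\cI'}\min(\max(\tilde p_\e,0),T)=\int_0^T1_{\cI'\cap\{\tilde p_\e>s\}}\,ds .
\]
The set $\{\tilde p_\e>T\}$ consists of at most $D$ intervals, each of length at most $K/T$ by Chebyshev's inequality. Therefore
\[
\|p_\e-w\|_{L^1(\cI')}\le K\e+KDT^{-\kappa}.
\]
Let $t=\sqrt\e-\e$. For an interval $\Delta\subset\cI'$ we have $\|1_\Delta*P_t-1_\Delta\|_{L^1}\le Kt\log(1/t)$. Hence
\[
\|w*P_t-w\|_{L^1}\le KDT\,t\log(1/t).
\]
Now $p_{\sqrt\e}=p_\e*P_t$, and the part of $p_\e$ outside $\cI'$ contributes $O(t)$ to this convolution on $\cI''$. So, for small $\e$,
\[
\|p_{\sqrt\e}-p_\e\|_{L^1(\cI'')}\le KD\big(T^{-\kappa}+Tt\log(1/t)\big)\le\e^{\kappa/5}.
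\]
Along $\e=2^{-2^j}$, the functions $p_\e$ thus form a Cauchy sequence in $L^1(\cI'')$. They converge weakly to $\mu$, so $\mu$ has a density on $\cI''$.
\end{proof}

\end{document}
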